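\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}

\title{Oscillatory motions and the Jacobi constant in the restricted planar circular three body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guardia, Mart\'in and Seara proved that the restricted planar circular three body problem has oscillatory motions for every mass ratio, on the prograde levels of the Jacobi constant $J$ which lie beyond an unspecified threshold. We study which levels carry such motions. For every mass ratio we obtain them on all levels $|J|\ge2$, prograde or retrograde, with at most finitely many exceptions. For small mass ratio we obtain them on \emph{every} level.

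The natural common extension, to all mass ratios and all levels, is false. For an open set of parameters, which contains the case of equal masses and $J=3/4$, every orbit arriving parabolically from infinity is ejected hyperbolically, and there are no oscillatory motions. The proofs are not computer assisted.
\end{abstract}

\tableofcontents

\section{Introduction}

Two bodies of masses $1-\mu$ and $\mu\in(0,1/2]$, the \emph{primaries}, revolve on circles about their center of mass, and a third body of zero mass moves in their plane under their attraction. This is the restricted planar circular three body problem (RPC3BP). In the usual units its Hamiltonian is
\begin{equation}\label{H}
H(q,p,t)=\frac{|p|^2}{2}-\frac{1-\mu}{|q+\mu q_0(t)|}-\frac{\mu}{|q-(1-\mu)q_0(t)|},
\end{equation}
with $q_0(t)=(\cos t,\sin t)$, and it preserves the Jacobi constant
\begin{equation}\label{J}
\JJ=H-(q_1p_2-q_2p_1).
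\end{equation}
The classical normalization of this constant is $-2\JJ$. We ask on which levels $\JJ=J$ there are \emph{oscillatory orbits}. By this we mean solutions without collisions such that
\[
\limsup_{t\to\pm\infty}|q|=\infty\qquad\text{and}\qquad\liminf_{t\to\pm\infty}|q|<\infty .
\]

According to Chazy's classification (see \cite{AKN}), a solution defined for all positive times has one of four final motions:
\begin{itemize}
\item hyperbolic: $|q|\to\infty$ and $|\dot q|$ has a positive limit;
\item parabolic: $|q|\to\infty$ and $\dot q\to0$;
\item bounded;
\item oscillatory in the future: $q$ is unbounded but does not tend to infinity.
\end{itemize}
The same holds in the past. On the level $\JJ=J$, the angular momentum of a parabolic orbit tends to $-J$. We therefore call the level \emph{prograde} if $J<0$ and \emph{retrograde} if $J>0$.

The first oscillatory motions were found by Sitnikov \cite{Sit} in a spatial problem. Moser \cite{Mos} derived them from intersections of the invariant manifolds of infinity, constructed by McGehee \cite{McG}. For the RPC3BP, Llibre and Sim\'o \cite{LS} obtained them for large Jacobi constant and exponentially small $\mu$, and Xia \cite{Xia} proposed an extension by analyticity in $\mu$. Guardia, Mart\'in and Seara \cite{GMS} proved their existence for every $\mu\in(0,1/2]$ and all sufficiently large Jacobi constants. With the sign in \eqref{J}, the levels treated there are the prograde ones with $J\ll-1$.

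Outside this regime the known results concern particular parameters. There are computer assisted proofs for the Sun--Jupiter \cite{CGMSZ} and Earth--Moon \cite{Pas} mass ratios. For small $\mu$, Guardia, Lamas and Seara construct oscillatory orbits close to collision, for $J$ near $0$ in \cite{GLS1} and on a level near $J=-1$ in \cite{GLS2}. In a different model, the restricted isosceles problem, Paradela and Terracini \cite{PT} reach almost every value of the conserved quantity. We refer to \cite{GMSS,GMPS} for the elliptic and the full problems, and to \cite{GK} for the Hausdorff dimension of the set of oscillatory motions.

Our first result extends the main theorem of \cite{GMS} to an explicit range, which includes retrograde levels.

\begin{theorem}[Main Theorem: any mass ratio]\label{T1}
For every $\mu\in(0,1/2]$ there is a finite set $F_\mu$ such that each level $\JJ=J$ with $|J|\ge2$ and $J\notin F_\mu$ contains uncountably many oscillatory orbits. Moreover $F_\mu\subset(-J_0,J_0)$, with $J_0$ independent of $\mu$.
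\end{theorem}

For small mass ratio no restriction on $J$ is needed.

\begin{theorem}[Main Theorem: any Jacobi constant]\label{T2}
There is $\mu_0>0$ such that, for every $\mu\in(0,\mu_0)$ and every $J\in\RR$, the level $\JJ=J$ contains uncountably many oscillatory orbits.
\end{theorem}

These statements suggest that oscillatory orbits exist for all $\mu\in(0,1/2]$ and all $J\in\RR$. This is not so.

\begin{theorem}[Levels without oscillatory motions]\label{T3}
For all $(\mu,J)$ in a neighborhood of $(1/2,3/4)$, no orbit of the level $\JJ=J$ is oscillatory in the future or in the past. This remains true if orbits are continued through collisions.
\end{theorem}

Thus neither the restriction on $J$ in Theorem~\ref{T1} nor the one on $\mu$ in Theorem~\ref{T2} can be dropped. We do not know whether the sets $F_\mu$ are empty, and we do not decide the range $|J|<2$ for general $\mu$.

The existence proofs use three known ideas: Moser's reduction to the manifolds of infinity \cite{Mos}, their extension to complex time up to the singularities of the Kepler parabola \cite{GMS}, and analytic continuation in a parameter \cite{Mos,Xia,PT}. Unlike \cite{GMS}, we prove neither transversality nor an asymptotic formula for the splitting. By reversibility it is enough that the manifolds do not coincide, and this can be checked at a single complex point, where their distance is not exponentially small. Theorem~\ref{T3} rests on a feature of Euler's problem of two fixed centers: a parabolic orbit which passes between equal centers reverses its angular momentum. When the centers rotate, this turns into a gain of energy for retrograde orbits.

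In Section~\ref{S2} we state the results on the invariant manifolds and deduce from them the three theorems above. The manifolds are constructed in Section~\ref{S3} and compared in Section~\ref{S4}. Section~\ref{S5} deals with the passage between the primaries. Two computations are deferred to the appendices.

\section{The invariant manifolds of infinity}\label{S2}

We write $G=-J$. Let $(r,\phi)$ be polar coordinates in the rotating frame, $y=\dot r$, and $L$ the angular momentum. The motion is generated by
\begin{equation}\label{level}
\JJ=\frac{y^2}2+\frac{L^2}{2r^2}-L-\frac1r-U(r,\phi)=-G .
\end{equation}
For $r>1$, in terms of Legendre polynomials,
\begin{equation}\label{U}
U=\sum_{n\ge2}m_n\frac{P_n(\cos\phi)}{r^{n+1}},\qquad m_n=\mu(1-\mu)\left((1-\mu)^{n-1}-(-\mu)^{n-1}\right)\ge0 .
\end{equation}
The flow is reversed by $\RRR(r,\phi,y,L)=(r,-\phi,-y,L)$. We denote by $W^s$ and $W^u=\RRR W^s$ the sets of orbits of the level which are parabolic in the future and in the past respectively.

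\subsection{The RPC3BP far from the primaries}

Put $\Om=-\dot\phi=1-L/r^2$. Where $\Om>0$ and $\Om^2>2U/r^2$, define
\[
\Om_0=\sqrt{\Om^2-2U/r^2},\qquad \bar\Om=\frac{\Om+\Om_0}2,\qquad L_0=r^2(1-\Om_0),\qquad E=L_0-G .
\]
Then \eqref{level} gives
\begin{equation}\label{E}
E=\frac{y^2}2+\frac{L_0^2}{2r^2}-\frac1r,\qquad L-L_0=-\frac U{\bar\Om}.
\end{equation}
Differentiating the first identity, and using $\dot y=L^2/r^3-1/r^2+\pa_rU$, we get
\begin{equation}\label{Edot}
\dot E=yF,\qquad F=\frac1{\Om_0}\left(\pa_rU+\frac{2U}r\Big(1-\frac1{\bar\Om}\Big)\right).
\end{equation}
So $E$ is a corrected Kepler energy, whose variation is an integral with respect to $r$.

For large $R$ consider the annuli $\Sigma^\pm=\{r=R,\ \pm y>0,\ |L-G|<1\}$, with coordinates $(\phi,L)$. An \emph{apocenter} is a point with $r>R$, $y=0$ and $|L-G|<1$. The next proposition is essentially classical \cite{McG,Mos,LS}. We prove it in Section~\ref{S3}.

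\begin{proposition}\label{local}
Let $G$ range in a compact interval, let $\mu\in[0,1/2]$, and let $R$ be large.
\begin{enumerate}
\item There is a curve $\ga^s=\{L=L^s(\phi)\}\subset\Sigma^+$, with $L^s=G+\OO(\mu)$ real-analytic in $(\phi,\mu,G)$, whose points escape parabolically without returning to $r=R$. The points above it escape hyperbolically. The points below it reach an apocenter and return to $\Sigma^-$. In negative time the same holds for $\ga^u=\RRR\ga^s=\{L=L^u(\phi)\}\subset\Sigma^-$.
\item The orbit of an apocenter with radius $r$ reaches $\Sigma^-$ below $\ga^u$. As $r\to\infty$, the point of arrival tends to $\ga^u$ and the increment of $\phi$ tends to $-\infty$.
\end{enumerate}
\end{proposition}

\subsection{Main results: intersection of the invariant manifolds}

\begin{definition}\label{split}
A level is \emph{split} if, for some $R$ as above, there is an arc $I=\ga^u\cap\{\phi_1\le\phi\le\phi_2\}$ with the following properties. The flow defines an analytic map $\PP$ from a connected neighborhood of $I$ into $\Sigma^+$, and the function
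\[
\Delta=(L-L^s(\phi))\circ\PP
\]
has opposite signs at the ends of $I$. We allow regularized collisions between the two sections, provided the initial points which lead to them are zeros of an analytic function $\psi\not\equiv0$.
\end{definition}

\begin{theorem}\label{Tsplit}
\begin{enumerate}
\item There is $G_0$ such that all levels with $|G|\ge G_0$ are split, for every $\mu\in(0,1/2]$.
\item For each $\mu\in(0,1/2]$, all but finitely many levels with $|G|\ge2$ are split.
\item For each $G_*\in\RR$, all levels with $\mu>0$ and $(\mu,G)$ close to $(0,G_*)$ are split.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Teject}
For $\mu=1/2$ and $J=3/4$, every orbit of $W^u$, continued through collisions, is hyperbolic in the future.
\end{theorem}

\subsection{From the invariant manifolds to oscillatory motions}

\begin{proposition}\label{osc}
A split level contains uncountably many oscillatory orbits.
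\end{proposition}

\begin{proof}
Take a thin box $N=\{\phi_1\le\phi\le\phi_2,\ 0\le L^u(\phi)-L\le\delta\}$ on which $\PP$ is defined, and such that $\Delta$ has opposite signs on its two vertical sides. Call \emph{spiral} an analytic curve $c:[a,b)\to\Sigma^-$ whose points come from apocenters of radius tending to infinity, and along which the lifted angle tends to $-\infty$, as the parameter tends to $b$. By Proposition~\ref{local}, the apocenters $(r,\phi,y)=(x,0,0)$ with $x$ large give a first spiral, parameterized by $x$.

A spiral tends to $\ga^u$ from below. Hence there are infinitely many disjoint compact parameter intervals which it maps into $N$, joining the vertical sides. Write $\psi=(L-L^u(\phi))^j\psi_1$ with $\psi_1\not\equiv0$ on $I$. This shows that, on all but finitely many of these intervals, $\psi\circ c$ is not identically zero, and so has finitely many zeros.

Choose one such interval, on which all the apocenters exceed a prescribed radius. Since $\Delta\circ c$ changes sign on it, it contains a half-open subinterval on which $\Delta\circ c<0$ and $\psi\circ c\ne0$, and at whose open end $\Delta\circ c\to0$. On this subinterval $\PP\circ c$ tends to a point of $\ga^s$ from below. The next return to $\Sigma^-$ is therefore a new spiral.

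Iterating, we get nested compact intervals of values of $x$, with the $n$-th apocenter larger than $n$. A point in their intersection has a forward orbit which is free of collisions, is unbounded, and returns infinitely often to $r=R$. Its initial point is fixed by $\RRR$, so the backward orbit has the same properties. At each step there are at least two disjoint choices, so we obtain uncountably many values of $x$. They give different orbits, because an orbit with two points fixed by $\RRR$ is periodic.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Theorem~\ref{T1} follows from Proposition~\ref{osc} and items 1 and 2 of Theorem~\ref{Tsplit}. For Theorem~\ref{T2}, use item 1 when $|G|\ge G_0$, and item 3 together with the compactness of $[-G_0,G_0]$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
For large $r$ we have $\dot y\ge-2/r^2$. Hence an orbit is hyperbolic if and only if it reaches a point with $r$ large, $y>0$ and $y^2>4/r$. This condition is open in the initial point and in the parameters of the regularized flow. By Theorem~\ref{Teject} and the compactness of $\ga^u$, for $(\mu,J)$ near $(1/2,3/4)$ all orbits through a neighborhood of $\ga^u$ are hyperbolic in the future.

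Along an orbit which is oscillatory in the future, $r$ has arbitrarily large local maxima. There $y=0$ and $\dot y\le0$, so $L^2\le2r$, and \eqref{level} gives $L-G=\OO(1/r)$. These points are apocenters. By Proposition~\ref{local} the orbit enters the above neighborhood of $\ga^u$, which is a contradiction. The statement for the past follows by reversibility.
\end{proof}

\section{Existence of the invariant manifolds}\label{S3}

We write the unstable manifold as a graph over a domain which contains the pericenter when $|G|$ is large. Put
\[
w=ry,\qquad u=\frac12\Big(G^2w+\frac{w^3}3\Big),\qquad \rho=\frac{du}{dw}=\frac{w^2+G^2}2 .
\]
On a Kepler parabola, $u$ is the time from pericenter and $\rho=r$. In general, \eqref{E} gives
\begin{equation}\label{r}
r=\rho+GE+E^2/2-r^2E ,
\end{equation}
and one computes $\dot w=1/r+2E+r\Om_0F$. We use $(u,\phi,E)$ as coordinates, with $\Om_0=1-(G+E)/r^2$ and $\Om=(\Om_0^2+2U/r^2)^{1/2}$. Taking $s=\phi_0-\phi$ as time,
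\begin{equation}\label{sys}
\frac{du}{ds}=\frac{\rho}{\Om}\Big(\frac1r+2E+r\Om_0F\Big)=:1+a,\qquad \frac{dE}{ds}=\frac{wF}{r\Om}=:f .
\end{equation}
We allow $u,E,\mu,G,\phi_0$ to be complex, with $|\mu|<1$ and $|\Im\phi_0|<1$, while $s\le0$ is real. For $d>0$ set
\[
m(s)=\big(|G|(d+|s|)\big)^{1/2}+(d+|s|)^{2/3}.
\]

\begin{lemma}\label{fix}
Given $c\ge1$ and a large enough $A$, there is $d_*$ with the following property. Let $d\ge d_*$ and $u_0\in\mathbb C$. Suppose that a holomorphic branch $w(u)$ satisfies
\begin{equation}\label{cone}
c^{-1}m(s)\le|\rho|\le c\,m(s),\qquad |w|\le\frac{c|\rho|^2}{d+|s|}
\end{equation}
whenever $s\le0$ and $|u-u_0-s|\le|s|/10$. Then \eqref{sys} has a unique solution on $s\le0$ with $|u(s)-u_0-s|\le|s|/20$ and $|E(s)|\le Am(s)^{-3}$. Along it,
\begin{equation}\label{fbound}
|f|\le\frac{A|\mu|}{m(s)^3(d+|s|)},\qquad |E|\le\frac{A|\mu|}{m(s)^3}.
\end{equation}
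The function $E^u(u_0,\phi_0)=E(0)$ is holomorphic in $(u_0,\phi_0,\mu,G)$.
\end{lemma}

\begin{proof}
Consider the pairs $(v,E)$ of continuous functions of $s\le0$, where $v=u-u_0-s$, with the norm
\[
\max\Big\{10\sup|v|/|s|,\ \sup m^3|E|/(2A)\Big\}.
\]
On the unit ball we have $|\rho|\ge d^{2/3}/c$, $|G|\le c^2|\rho|^2/d$ and $E=\OO(\rho^{-3})$. Hence \eqref{r} has a holomorphic solution $r$ close to $\rho$, and $r/\rho$, $\Om$ and $\Om_0$ tend to $1$ uniformly as $d\to\infty$. By \eqref{U} and \eqref{Edot}, $|F|\le K|\mu||\rho|^{-4}$ with an absolute constant $K$. So for large $d$ we get $|a|\le1/40$, and also the first bound in \eqref{fbound} with $A/2$ in place of $A$, provided $A$ is large in terms of $c$. Since $m^{-3}(d+|s|)^{3/2}$ decreases with $|s|$,
\[
\int_{-\infty}^s\frac{ds'}{m(s')^3(d+|s'|)}\le\frac{2}{3m(s)^3}.
\]
Therefore the holomorphic operator $(v,E)\mapsto\big(\int_0^sa,\int_{-\infty}^sf\big)$ maps the unit ball into the ball of radius $1/4$. By Cauchy's inequality it is a contraction, with constant $1/2$, on the ball of radius $1/2$. Its fixed point is the required solution, and it depends holomorphically on the data.
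\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
In the region $r\ge R$, $|L-G|\le2$ we have $\dot y\le-1/(2r^2)$, $\Om\ge1/2$, $L-L_0=\OO(\mu r^{-3})$ and $F=\OO(\mu r^{-4})$. By \eqref{Edot}, on an arc where $r$ is monotone $E$ varies by $\OO(\mu(\min r)^{-3})$. Hence an orbit from $\Sigma^+$ stays in this region while $r\ge R$. Either it has an apocenter and returns to $\Sigma^-$, or $r\to\infty$ and $E\to E_\infty\ge0$. Returning is an open condition, and so is $E_\infty>0$. The orbit is parabolic exactly when $E_\infty=0$, and then
\begin{equation}\label{Epar}
E=\OO(\mu r^{-3}).
\end{equation}

For bounded $G$ and large negative $u_0$, the branch $w\sim-(-6u)^{1/3}$ satisfies \eqref{cone} with $d=|u_0|$. This persists for nearby complex $u_0$ and $G$. For real data the solutions given by Lemma~\ref{fix} are real and parabolic in the past. Conversely, by \eqref{Epar} for negative times, every such parabolic orbit satisfies the bounds of the lemma. Thus, near infinity, $W^u$ is the graph $E=E^u(u,\phi)$. On it $r=\rho(1+\OO(\rho^{-2}))$, so $\pa_ur\ne0$ by Cauchy's inequality. Its intersection with $r=R$ is then an analytic graph $\ga^u$ over $\phi$, and we put $\ga^s=\RRR\ga^u$.

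Each component of $\Sigma^+\setminus\ga^s$ lies in one of the two open sets above. Points with $y$ near $0$ return, and points with $E$ near $1$ escape. This proves item 1.

At an apocenter of radius tending to infinity, $E\to0$. The points of arrival thus stay in a compact part of $\Sigma^-$. By openness, the backward orbit of a limit point neither returns nor is hyperbolic, so the point belongs to $\ga^u$. The time of flight tends to infinity and $\dot\phi\le-1/2$. This proves item 2.
\end{proof}

\section{The difference between the manifolds}\label{S4}

In this section we prove Theorem~\ref{Tsplit}.

\subsection{The first pericenter}

\begin{lemma}\label{peri}
Let $\mu\in[0,1/2]$ and $|G|\ge2$. Every orbit of $W^u$, followed from infinity, reaches $y=0$. The first time it does so, $r>3/2$ and $\dot y>0$.
\end{lemma}

\begin{proof}
Let
\[
\bar U(r)=U(r,0)=\frac{\mu(1-\mu)}{r(r-1+\mu)(r+\mu)}.
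\]
Since $m_n\ge0$, for $r>1$ we have $|U|\le\bar U$ and $|\pa_rU|\le|\bar U'|$. Moreover
\[
3\bar U\le r|\bar U'|\le\Big(2+\frac r{r-1}\Big)\bar U,\qquad \bar U\le\frac1{4r^2\sqrt{r^2-1}}.
\]
For the last bound put $x=r+\sqrt{r^2-1}$ and $\delta=1-2\mu$. Then $r\bar U\le x^{-2}$ is equivalent to $2\delta\le\delta^2x+1/x$, and $x^2\ge4r\sqrt{r^2-1}$.

In particular $\bar U\le\min\{0.1,\,0.23/r^2\}$ for $r\ge3/2$, and $r\bar U\le0.044$ for $r\ge5/2$. For $3/2\le r\le5/2$,
\begin{equation}\label{three}
L^2-r^3\dot y\le r+\frac{2+r/(r-1)}{4\sqrt{r^2-1}}<3,
\end{equation}
since the middle term is convex and the bound holds at the endpoints. Finally, by \eqref{Edot},
\begin{equation}\label{Fb}
|F|\le|\bar U'|\,\Om_0^{-1}\big(1+\tfrac23|1-1/\bar\Om|\big).
\end{equation}

Consider the maximal arc of the orbit, starting at infinity, on which $y<0$. We show that on its closure $r>3/2$, and that $y=0$ implies $\dot y>0$ there. This is enough: if $y<0$ for all times, the $\omega$-limit set would contain an orbit with $y\equiv0$.

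\emph{The region $r\ge5/2$.} As long as $\Om,\Om_0>1/2$, \eqref{Fb} and \eqref{E} give $|E|\le\frac{10}3\bar U$ and $|L-L_0|\le2\bar U$. So $\kappa=L-G+U$ satisfies $|\kappa|\le\frac{19}3\bar U$. By \eqref{level}, $L^2+r^2y^2=2r+2r^2\kappa$, whence $(L/r^2)^2<0.17$. Thus $\Om,\Om_0>0.55$, and the estimates hold throughout this region. Where $y=0$,
\[
r^2\dot y=1+2r\kappa+r^2\pa_rU\ge1-\left(\tfrac{38}3+\tfrac{11}3\right)0.044>0 .
\]

\emph{The region $r\le5/2$, for $G\ge2$.} By \eqref{level},
\[
G\le\frac1r+\frac{0.23}{r^2}+L-\frac{L^2}{2r^2}.
\]
At $r=3/2$ the right hand side is less than $2$ for every $L$, so this circle is not reached. If $\dot y\le0$, then $L<\sqrt3$ by \eqref{three}. This gives $G\le\sqrt3+1/r-1.27/r^2<2$, which is false.

\emph{The region $r\le5/2$, for $G\le-2$.} Follow the orbit from infinity while $r\ge3/2$. As long as $L,L_0<0$, we have $\Om,\Om_0>1$ and $|\Om-\Om_0|\le0.045$. Then \eqref{Fb} gives $|F|\le1.02|\bar U'|$. Hence $|E|\le0.102$, $L_0\le-1.898$ and $L\le-1.79$, and the estimates persist. By \eqref{three}, $\dot y>0$ for $r\le5/2$. At $r=3/2$, \eqref{E} would give $y^2/2\le0.102+\frac23-\frac29(1.898)^2<0$, so this circle is not reached.
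\end{proof}

By Lemma~\ref{peri}, the first pericenters of the orbits of $W^u$ form an analytic embedded circle $\Gamma^u$ in the surface $\Pi=\{y=0,\ \dot y>0\}$. It winds once around the origin. It depends analytically on $G$ in a neighborhood of $\{|G|\ge2\}$. Put $\Gamma^s=\RRR\Gamma^u$.

\begin{lemma}\label{cross}
If $\Gamma^u\ne\Gamma^s$, the level is split.
\end{lemma}

\begin{proof}
On $\Pi$ we have $\pa_r\JJ=-\dot y\ne0$, so $(\phi,L)$ are local coordinates, in which $\RRR(\phi,L)=(-\phi,L)$. There is a point of $\Gamma^u$ at which $\phi$ passes through $0$ changing sign. It also belongs to $\Gamma^s$. It is an isolated intersection, because the two analytic circles are different.

Near this point there are two possibilities. If $\Gamma^u$ is a graph $L=\chi(\phi)$, then the odd function $\chi(\phi)-\chi(-\phi)$ changes sign. Otherwise $\Gamma^u$ is a graph $\phi=\chi(L)$, where $\chi$ changes sign, and $\Gamma^s$ is $\phi=-\chi(L)$. In both cases $\Gamma^u$ passes from one side of $\Gamma^s$ to the other. Transporting this crossing to $\Sigma^\pm$ by the flow proves the lemma.
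\end{proof}

\subsection{Large Jacobi constant}

\begin{proposition}\label{large}
There is $G_0\ge2$ such that $\Gamma^u\ne\Gamma^s$ for all $|G|\ge G_0$ and $\mu\in(0,1/2]$.
\end{proposition}

\begin{proof}
Put $g=|G|$, $\eps=G/g$ and $\tau=w/g$. Then
\begin{equation}\label{sing}
\rho=\frac{g^2}2(1+\tau^2),\qquad u\mp\frac{ig^3}3=\frac{g^3}6(\tau\mp i)^2(\tau\pm2i).
\end{equation}
The real branch $\tau=2\sinh(\frac13\operatorname{arcsinh}(3u/g^3))$ extends to the plane cut along the imaginary axis from $\pm ig^3/3$ to infinity. There $(\Im\tau)^2\le1+(\Re\tau)^2/3$, so $\tau$ stays away from $\pm2i$. Let $\delta(u)$ be the distance from $u$ to $\{\pm ig^3/3\}$. By \eqref{sing}, up to absolute constants,
\[
|\rho|^2\asymp\delta\,(g+|w|)\asymp\delta\,(g+\delta^{1/3}).
\]
Consider the rectangle $D=\{|\Re u|<1,\ |\Im u|<g^3/3-d_1\}$, where $d_1$ is a large absolute constant. If $u_0\in D$ and $|u-u_0-s|\le|s|/10$, then $u$ avoids the cuts and $\delta(u)\asymp\delta(u_0)+|s|$. So \eqref{cone} holds with $d=\delta(u_0)$ and an absolute $c$. By Lemma~\ref{fix}, $E^u$ is holomorphic for $u\in D$.

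For real data, $u$ increases along the solutions and has the sign of $y$. Hence $\Gamma^u$ is the graph of $E^u(0,\cdot)$, and near $u=0$ the graph of $E^u$ is swept out by the orbits through $\Gamma^u$. The same holds for $\Gamma^s$ and $E^s(u,\phi)=E^u(-u,-\phi)$. If $\Gamma^u=\Gamma^s$, it follows that $E^u=E^s$ on $D\times\TT$.

Suppose that this happens along a sequence $(\mu,G)$ with $g\to\infty$ and $\eps$ fixed. We evaluate at $u_0=i(g^3/3-d)$, where $d=2d_1$, and at real $\phi_0$. Put $\omega=2i(u-ig^3/3)$. By \eqref{sing} and \eqref{r}, for bounded $s$,
\[
w/g\to i,\qquad r/\sqrt g\to\omega^{1/2},\qquad \Om,\Om_0\to\Om_*:=1-\eps/\omega ,
\]
with the principal square root. So $\omega(s)$ converges, locally uniformly, to the solution of
\begin{equation}\label{omega}
\frac{d\omega}{ds}=\frac{2i}{1-\eps/\omega},\qquad\omega(0)=2d .
\end{equation}
Only the term $n=2$ of \eqref{U} survives in the limit, uniformly in $\mu$. With $\Phi=\omega^{-3/2}/\Om_*$ we find
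\[
\frac{g^{3/2}f}{\mu(1-\mu)}\longrightarrow-iP_2(\cos\phi)\,\frac{\omega^{-5/2}}{\Om_*^2}\Big(1+\frac2{\Om_*}\Big)=P_2(\cos(\phi_0-s))\frac{d\Phi}{ds}.
\]
By \eqref{fbound}, the left hand side is $\OO((d+|s|)^{-5/2})$ uniformly, so dominated convergence applies to $E^u=\int_{-\infty}^0f\,ds$. Moreover $E^s(u_0,\phi_0)=\overline{E^u(u_0,-\phi_0)}$, and the solution of \eqref{omega} satisfies $\omega(-s)=\overline{\omega(s)}$. Therefore
\[
\frac{g^{3/2}}{\mu(1-\mu)}(E^u-E^s)(u_0,\phi_0)\longrightarrow\int_{-\infty}^\infty P_2(\cos(\phi_0-s))\frac{d\Phi}{ds}\,ds .
\]
By \eqref{omega}, $e^{2is}=e^{\omega-2d}(\omega/2d)^{-\eps}$ and $2i\Phi\,ds=\omega^{-3/2}d\omega$. After an integration by parts, the coefficient of $e^{-2i\phi_0}$ in the limit is
\[
-\frac{3i}4\int_{-\infty}^\infty e^{2is}\Phi\,ds=-\frac38e^{-2d}(2d)^\eps\int e^\omega\omega^{-3/2-\eps}\,d\omega=-\frac{3\pi i}4\,\frac{e^{-2d}(2d)^\eps}{\Gamma(3/2+\eps)}.
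\]
The last step is Hankel's formula for the Gamma function. Indeed, the path goes from $-i\infty$ to $i\infty$ to the right of the origin, and $|e^\omega\omega^{-\eps}|$ is constant on it, so it can be bent around the negative axis. The result is not zero for $\eps=\pm1$, a contradiction.
\end{proof}

Together with Lemma~\ref{cross}, this proves item 1 of Theorem~\ref{Tsplit}.

\subsection{Continuation in the Jacobi constant}

Fix $\mu\in(0,1/2]$. Let $\mathcal Z$ be the set of $G$ with $\Gamma^u=\Gamma^s$, within an open half-line which contains $[2,\infty)$ and on which $\Gamma^u$ is analytic. This set is relatively closed. For $G$ near a point of $\mathcal Z$, the function $\Delta$ is defined on the whole of $\ga^u$ and is analytic in $(\phi,G)$. Moreover $G\in\mathcal Z$ if and only if $\Delta(\cdot,G)\equiv0$. So every point of $\mathcal Z$ is either isolated or interior.

The interior of $\mathcal Z$ is thus open and closed, and it is empty by Proposition~\ref{large}. Hence $\mathcal Z\cap[2,G_0]$ is finite. The same argument applies to $G\le-2$. By Lemma~\ref{cross}, item 2 of Theorem~\ref{Tsplit} follows.

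\subsection{Small mass ratio}

We prove item 3. For $\mu=0$ the orbits of $W^u$ are the rotations of one Kepler parabola, with pericenter $G_*^2/2$. The small primary is at the point $e=(1,0)$ of the rotating frame.

\emph{The case $|G_*|>\sqrt2$.} The parabolas stay in $r>1$. Let $(r_h(t),\phi_h(t))$ be the one with pericenter at $t=0$ and $\phi=0$, and define the Melnikov potential
\begin{equation}\label{M}
M(\alpha)=\int_{-\infty}^\infty U_1(r_h(t),\phi_h(t)+\alpha)\,dt,\qquad U_1=\pa_\mu U|_{\mu=0}=\frac1{|q-e|}-\frac1r-\frac{\cos\phi}{r^2}.
\end{equation}
We have $\dot L=\pa_\phi U=\OO(\mu r^{-3})$, and $L\to G$ at the parabolic end of an orbit. By dominated convergence, $\Delta/\mu\to M'(\alpha)$ on $\ga^u$ as $(\mu,G)\to(0,G_*)$. Here $\alpha$ differs from the coordinate $\phi$ of $\ga^u$ by a constant. The next proposition, proved in Appendix~\ref{AA}, shows that $M'$ takes both signs. Hence these levels are split.

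\begin{proposition}\label{Mel}
For every $|G_*|>\sqrt2$, the function $M$ is not constant.
\end{proposition}

\emph{The case $|G_*|\le\sqrt2$.} For $G_*=0$ we continue the parabolas through the collision with the large primary. Let
\[
\mathcal D(\phi)=\int\frac{dt}{|q-e|},
\]
taken over the part in $r\le R$ of the parabola which enters $\Sigma^-$ at the angle $\phi$. A parabola meets $r=1$ once or twice, so one or two values of $\phi$ lead to $q=e$. On a complementary arc, $\mathcal D$ is smooth and tends to $+\infty$ at both ends. So $\mathcal D'$ is unbounded above and below on this arc.

On any compact subarc, $\PP$ is defined and analytic for $(\mu,G)$ near $(0,G_*)$. If $G_*=0$ we use here the Levi-Civita regularization of the large primary (see \cite{Sze}). Let $Q=q+\mu e$ be the position relative to that primary, and let $L_1$ be the angular momentum of the relative motion. Then
\[
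\dot L_1=\mu\,(Q\times e)\left(|Q-e|^{-3}-1\right),
\]
which is regular at $Q=0$. On $\Sigma^\pm$ we have $L_1=L+\OO(\mu)$, and also $L^{u,s}=G+\OO(\mu)$. Since $\pa_\phi|q-e|^{-1}=(q\times e)|q-e|^{-3}$, we obtain
\[
\limsup_{(\mu,G)\to(0,G_*)}|\Delta(\phi)/\mu-\mathcal D'(\phi)|\le K,
\]
with $K$ independent of $\phi$. We take for $I$ a subarc at whose ends $\mathcal D'>K$ and $\mathcal D'<-K$.

Collisions can only occur when $G_*=0$. In that case let $\psi$ be the value of $L_1$ at the minimum of $|Q|$. It is analytic, because this minimum is nondegenerate in regularized time. It vanishes on the collision orbits. It is not identically zero, because it equals $L$ when $\mu=0$. This completes the proof of Theorem~\ref{Tsplit}.

\section{The passage between the primaries}\label{S5}

We now prove Theorem~\ref{Teject}. Throughout, $\mu=1/2$ and $J=3/4$.

In the rotating frame put $q_1+iq_2=\frac12\cosh(\xi+i\eta)$. The cylinder $(\xi,\eta)\in\RR\times\TT$ covers the plane twice, and $\xi=0$ is the segment between the primaries. Let $p$ and $P$ be the momenta conjugate to $\xi$ and $\eta$, and write
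\[
\theta=2\eta,\qquad C=\cosh2\xi,\qquad S=\sinh2\xi,\qquad T=S/C .
\]
The conformal factor of the change is $(C-\cos\theta)/8$. The potential is $4\cosh\xi/(C-\cos\theta)$, and $L=(p\sin\theta+PS)/(C-\cos\theta)$. The level becomes
\begin{equation}\label{K}
p^2+P^2-\tfrac14(p\sin\theta+PS)=\cosh\xi+\tfrac J4(C-\cos\theta).
\end{equation}
In the time $\tau$ defined by $dt=\frac18(C-\cos\theta)\,d\tau$, the equations of motion are
\begin{equation}\label{reg}
\begin{aligned}
\xi'&=p-\tfrac18\sin\theta, & p'&=\tfrac14CP+\tfrac12\sinh\xi+\tfrac J4S,\\
\eta'&=P-\tfrac18S, & P'&=\tfrac14(p\cos\theta+J\sin\theta).
\end{aligned}
\end{equation}
This is the Thiele--Burrau regularization of both collisions (see \cite{Sze}). It is available for all $\mu$ and $J$, and depends analytically on them. From \eqref{K} and \eqref{reg},
\begin{align}
(\xi')^2&=\cosh\xi+\tfrac J4(C-\cos\theta)-P^2+\tfrac14PS+\tfrac1{64}\sin^2\theta,\label{v}\\
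\xi''&=\tfrac14(C-\cos\theta)P+\tfrac12\sinh\xi+\left(\tfrac J4+\tfrac1{32}\cos\theta\right)S.\label{acc}
\end{align}
The reversibility lifts to the symmetry
\begin{equation}\label{sym}
(\xi,\eta,p,P)(\tau)\mapsto(-\xi,\eta,p,-P)(-\tau).
\end{equation}

We confine the orbits of $W^s$ between two barriers $p=b_\pm(\xi)$, where
\[
b_\pm=h_\pm\pm\tfrac18,\qquad h_\pm=\sqrt{\cosh\xi-\beta_\pm},\qquad\beta_+=\tfrac25,\quad\beta_-=\tfrac{15}{16}.
\]
Let $\xi_1=\log4$. At $\xi_1$ we have $\cosh\xi=17/8$, $\sinh\xi=15/8$, $C=257/32$ and $S=255/32$. The next lemma is proved in Appendix~\ref{AB}.

\begin{lemma}\label{bar}
At a point of \eqref{K} with $\eta'\le0$ the following holds.
\begin{enumerate}
\item If $\xi\ge\xi_1$ and $p=b_+(\xi)$, then $(p-b_+(\xi))'>0$.
\item If $\xi\ge0$ and $p=b_-(\xi)$, then $(p-b_-(\xi))'<0$.
\end{enumerate}
\end{lemma}

Let $\EE$ be the set of points of \eqref{K} with $\xi'>0$ which satisfy one of the following conditions:
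\begin{itemize}
\item $0\le\xi\le\xi_1$ and $P\ge-\xi/3$;
\item $\xi\ge\xi_1$, and either $\eta'\ge0$ or $p>b_+(\xi)$.
\end{itemize}

\begin{lemma}\label{esc}
The set $\EE$ is forward invariant, and $\xi\to+\infty$ along its orbits.
\end{lemma}

\begin{proof}
We first check that $\xi'$ stays away from zero in $\EE$. If $P\ge0$, then $\xi''\ge0$ by \eqref{acc}. If $P\le0$ and $\xi\le\xi_1$, then \eqref{v} gives
\[
(\xi')^2\ge\cosh\xi-\tfrac19\xi^2+\tfrac38\sinh^2\xi-\tfrac16\xi\sinh\xi\cosh\xi\ge1,
\]
because $\xi\coth\xi<9/4$ there. If $P\le0$ and $\xi\ge\xi_1$, then $\eta'<0$, so $p>b_+$ and $\xi'>h_+>1$. Hence, while the orbit is in $\EE$, $\xi'$ is at least the minimum of $1$ and its initial value. It remains to exclude the other ways of leaving $\EE$.

On the face $P=-\xi/3$, $\xi\le\xi_1$, we have $\xi'\ge1$, and so
\[
|P'|\le\tfrac14\sqrt{(\xi')^2+J^2}+\tfrac1{64}\le\tfrac{21}{64}\xi'<\tfrac13\xi' .
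\]
Thus $P+\xi/3$ increases there.

At $\xi=\xi_1$ the first condition implies the second. Indeed, if $-\xi_1/3\le P<S/8$, then \eqref{K} gives
\[
p^2+\tfrac14\sqrt{p^2+J^2}\ge\cosh\xi_1+\tfrac J4C-\tfrac19\xi_1^2-\tfrac1{12}\xi_1S>2.49 .
\]
For $|p|\le b_+(\xi_1)=1.438\ldots$ the left hand side is less than $2.48$. Since $p>-1/8$, we get $p>b_+$.

Finally, let $\xi\ge\xi_1$. If $\eta'=0$, then \eqref{v} and $h_+\le\sinh\xi$ give
\[
(\xi')^2\ge\cosh\xi+\tfrac38\sinh^2\xi>(h_++\tfrac14)^2,
\]
so $p>b_+$. An orbit could therefore only leave through $p=b_+$ with $\eta'<0$, and Lemma~\ref{bar} forbids this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Teject}]
Take an orbit of $W^s$, lifted so that $\xi\to+\infty$. By \eqref{E} and \eqref{Epar}, $ry=\sqrt{2r}+o(1)$. The change of variables gives $p=ry+o(1)$, $P=L+o(1)$ and $2r=\cosh\xi+o(1)$. Hence $p-h_\pm\to0$, and for large $\xi$
\[
b_-<p<b_+,\qquad\eta'<0 .
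\]
By Lemma~\ref{esc}, \emph{an orbit of $W^s$ never meets $\EE$}.

Follow this orbit backwards from a large value of $\xi$. As long as $\xi\ge0$ and $\xi'>0$, being outside $\EE$ forces $\eta'<0$. By compactness, the inequality in item 2 of Lemma~\ref{bar} also holds when $p-b_-$ is small. So $p-b_-$ stays above a positive constant. Since $b_-\ge1/8$, we have $\xi'\ge p-b_-$. The backward orbit therefore reaches $\xi=0$ with $\xi'>0$. It is not in $\EE$, so $P<0$ at that point.

Every orbit of $W^u$ is the image of such an orbit under \eqref{sym}. It thus crosses $\xi=0$ with $\xi'>0$ and $P>0$, that is, inside $\EE$. By Lemma~\ref{esc} it escapes to infinity. It is not parabolic, because it meets $\EE$. Hence it is hyperbolic.
\end{proof}

\appendix

\section{The Melnikov potential: proof of Proposition~\ref{Mel}}\label{AA}

Put $g=|G_*|>\sqrt2$ and $\eps=G_*/g$. The parabola is given by
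\[
r=\frac{g^2}2(1+\tau^2),\qquad t=\frac{g^3}2\Big(\tau+\frac{\tau^3}3\Big),\qquad\phi_h=2\eps\arctan\tau-t ,
\]
and $dt=gr\,d\tau$. Let $Z=re^{i\phi_h}=\frac{g^2}2(1+i\eps\tau)^2e^{-it}$, and let
\[
c_j=4^{-j}\binom{2j}j=\frac1\pi\int_0^1x^{j-1/2}(1-x)^{-1/2}dx .
\]
Expanding $|q-e|^{-1}$ in \eqref{M}, the coefficient of $e^{-ik\alpha}$ in $M$, for $k\ge2$, is $M_k=g\int_\RR Z^{-k}B_k(r)\,d\tau$, where
\[
B_k(r)=\sum_{j\ge0}c_jc_{j+k}r^{-2j}=\frac1\pi\int_0^1\frac{x^{k-1/2}\,dx}{\sqrt{(1-x)(1-x/r^2)}} .
\]
We show that some $M_k$ is not zero. For $\tau=a+i\sigma$ with $0\le\sigma<1$,
\[
|Z|=\frac{g^2}2\left((1-\eps\sigma)^2+a^2\right)\exp\Big(\frac{g^3\sigma}2\big(1+a^2-\tfrac13\sigma^2\big)\Big).
\]
This increases with $|a|$ and is at least $g^2a^2/2$, which justifies the shifts of contour below. Also $Z(i\sigma)>0$ and $\Re r\ge r(i\sigma)>0$.

\emph{Case $\eps=1$, $g^3\le4$.} We have
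\[
M_2=2g\int_0^\infty B_2(r)\,r^{-2}\cos2\phi_h\,d\tau,
\]
and $B_2$ is positive and decreasing. For $0\le\tau\le3/4$ we have $-\frac43\tau^3\le\phi_h\le(2-\sqrt2)\tau$. Hence $|2\phi_h|\le9/8$ and $\cos2\phi_h>0.43$ there. The integrals of $(1+\tau^2)^{-2}$ over $[0,3/4]$ and $[3/4,\infty)$ are $0.561\ldots$ and $0.223\ldots$ respectively. Since $0.43\cdot0.56>0.224$, we get $M_2>0$.

\emph{Case $\eps=1$, $g^3>4$.} The function $\log Z$ has a critical point $i\sigma_c$, where $\sigma_c\in(0,1)$ solves $(1-\sigma)^2(1+\sigma)=4/g^3$. At this point
\[
r^3=\frac{2(1+\sigma_c)}{1-\sigma_c}>1,\qquad(\log Z)''=\frac2{(1-\sigma_c)^2}+g^3\sigma_c>0 .
\]
So $|r|>1$ in the strip $0\le\sigma\le\sigma_c$, and we can move the contour to $\sigma=\sigma_c$. On this line $|Z|$ has a strict global minimum at $a=0$, and $\sqrt{\pi k}\,B_k\to(1-r^{-2})^{-1/2}$ uniformly as $k\to\infty$. By Laplace's method, $kZ(i\sigma_c)^kM_k$ has a positive limit.

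\emph{Case $\eps=-1$.} Now $Z(i\sigma)$ increases with $\sigma$. Let $\sigma_1\in(0,1)$ satisfy $r(i\sigma_1)=1$, and fix $\sigma_2\in(\sigma_1,1)$. In the strip $0\le\sigma\le\sigma_2$, the function $B_k(r)$ is holomorphic outside the segment $[i\sigma_1,i\sigma_2]$, with a logarithmic singularity at $i\sigma_1$. Move the contour to the two half-lines $\sigma=\sigma_2$, $a\ne0$, joined by a loop around this segment.

On the half-lines $B_k$ is bounded uniformly in $k$, so they contribute $\OO(Z(i\sigma_2)^{-k})$. On the segment $0<r<1$, and the two boundary values of $B_k$ are complex conjugate. Their imaginary parts have constant sign and absolute value
\[
\frac1\pi\int_{r^2}^1\frac{r\,x^{k-1/2}\,dx}{\sqrt{(1-x)(x-r^2)}}\ge r^{2k}.
\]
So the loop contributes, in absolute value, at least $2g\int_{\sigma_1}^{\sigma_2}(r^2/Z)^k\,d\sigma$. The $k$-th root of this quantity tends to $1/Z(i\sigma_1)>1/Z(i\sigma_2)$. Hence $M_k\ne0$ for large $k$. \qed

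\section{The barriers: proof of Lemma~\ref{bar}}\label{AB}

We treat both signs together and drop the index of $h$, $b$ and $\beta$. Put
\[
x=\cosh\xi,\qquad k=\frac{dh}{d\xi}=\frac{\sinh\xi}{2h},\qquad\lambda=\frac{1\mp\sin\theta}2\in[0,1],
\]
so that $|\cos\theta|=2\sqrt{\lambda(1-\lambda)}$. At $p=b$ we have $\xi'=h\pm\lambda/4$, and \eqref{reg} gives
\[
(p-b)'=\frac C4(Y-X),\qquad X=-P,\qquad Y=JT\mp\frac{\lambda k}C .
\]
In both cases of the lemma $Y\ge0$, and $\eta'\le0$ means $X\ge-S/8$. So $Y-X$ has the sign of $\Psi=(Y^2+YS/4)-(X^2+XS/4)$. Eliminating $X$ by \eqref{K},
\begin{equation}\label{Psi}
\Psi=Y^2-\frac J{4C}-\beta-\frac1{64}+\frac\lambda{16}\pm\frac\lambda4(2h-Tk)+\frac J4\cos\theta .
\end{equation}
We shall use $J=3/4$ and $T^2+C^{-2}=1$.

\emph{The upper barrier.} For $\xi\ge\xi_1$ we have $C>8$, $h>1.31$ and $k/h\le x/(2x-4/5)<0.616$. Hence
\[
\Lambda:=\tfrac14+2h-k(1+6/C)>1.4 .
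\]
Since $Y^2\ge J^2T^2-3\lambda k/(2C)$ and $\lambda\Lambda/4-J\sqrt\lambda/2\ge-J^2/(4\Lambda)$,
\[
\Psi\ge J^2T^2-\frac J{4C}-\frac25-\frac1{64}-\frac{J^2}{4\Lambda}>0.553-0.024-0.4-0.016-0.101>0 .
\]

\emph{The lower barrier.} By the convexity of $Y^2$ in $\lambda$,
\[
\Psi\le-(1-\lambda)A_0-\lambda A_1+\frac J2\sqrt{\lambda(1-\lambda)},
\]
where
\[
A_0=\frac{25}{64}+\frac3{16C}+\frac9{16C^2},\qquad A_1=\frac{57}{64}+\frac3{16C}+\frac h2-\frac{Tk}4-\Big(JT+\frac kC\Big)^2 .
\]
It is enough to show that $A_0A_1>J^2/16=0.0351\ldots$ Note that
\[
k^2=\frac{x^2-1}{4h^2}=\frac{h^2}4+\frac{15}{32}-\frac{31}{1024h^2}.
\]
So $k$ increases with $\xi$. The function $h/2-k^2$ decreases, because $h^3(1-h)\le27/256<31/256$.

Let $1\le x\le1.32$. By the Cauchy--Schwarz inequality $(JT+k/C)^2\le J^2+k^2$, so
\[
A_1\ge\frac{21}{64}+\frac3{16C}+\Big(\frac h2-k^2\Big)-\frac{Tk}4 .
\]
This bound and $A_0$ decrease with $x$. At $x=1.32$ we have $C=2.4848$, $h=0.61846\ldots$, $k=0.69658\ldots$ and $T=0.91544\ldots$ Thus $A_1>0.068$ and $A_0>0.55$, and $A_0A_1>0.037$.

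Let $x\ge1.32$. We have $k\le\bar k:=\sqrt{3x/8}$, because $x^2/2-45x/32+1$ has negative discriminant. Expanding the square in $A_1$ and using $T\le1$,
\[
A_1\ge\frac{21}{64}+\Big(\frac h2-\frac{\bar k}4\Big)-\frac{3\bar k/2-3/16}C-\frac{3(x-3/2)}{8C^2}.
\]
The term in parentheses increases with $x$, and exceeds $0.133$ at $x=1.32$. The next fraction decreases with $x$, and is less than $0.35$ at $x=1.32$. The last fraction is negative for $x<3/2$. For $x\ge3/2$ it is less than $0.011$, since $C\ge7/2$ and $x-3/2\le C/10$. Hence $A_1>0.1$. As $A_0>0.39$, we get $A_0A_1>0.039$. \qed

\begin{thebibliography}{CGMSZ22}

\bibitem[AKN88]{AKN} V.~I. Arnold, V.~V. Kozlov and A.~I. Neishtadt. \emph{Dynamical Systems III}. Springer, 1988.

\bibitem[CGMSZ22]{CGMSZ} M.~J. Capi\'nski, M.~Guardia, P.~Mart\'in, T.~M. Seara and P.~Zgliczy\'nski. Oscillatory motions and parabolic manifolds at infinity in the planar circular restricted three body problem. \emph{J. Differential Equations}, 320:316--370, 2022.

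\bibitem[GK26]{GK} A.~Gorodetski and V.~Kaloshin. On the Hausdorff dimension of oscillatory motions in three-body problems. arXiv:2610.25750, 2026.

\bibitem[GLS24]{GLS1} M.~Guardia, J.~Lamas and T.~M. Seara. Oscillatory motions, parabolic orbits and collision orbits in the planar circular restricted three-body problem. arXiv:2407.17343, 2024.

\bibitem[GLS25]{GLS2} M.~Guardia, J.~Lamas and T.~M. Seara. Second-species dynamics in the restricted planar circular three body problem: chaos, final motions and periodic orbits. arXiv:2512.20430, 2025.

\bibitem[GMPS22]{GMPS} M.~Guardia, P.~Mart\'in, J.~Paradela and T.~M. Seara. Hyperbolic dynamics and oscillatory motions in the 3 body problem. arXiv:2207.14351, 2022.

\bibitem[GMS16]{GMS} M.~Guardia, P.~Mart\'in and T.~M. Seara. Oscillatory motions for the restricted planar circular three body problem. \emph{Invent. Math.}, 203:417--492, 2016. arXiv:1207.6531.

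\bibitem[GMSS17]{GMSS} M.~Guardia, P.~Mart\'in, L.~Sabbagh and T.~M. Seara. Oscillatory orbits in the restricted elliptic planar three body problem. \emph{Discrete Contin. Dyn. Syst.}, 37:229--256, 2017.

\bibitem[LS80]{LS} J.~Llibre and C.~Sim\'o. Oscillatory solutions in the planar restricted three-body problem. \emph{Math. Ann.}, 248:153--184, 1980.

\bibitem[McG73]{McG} R.~McGehee. A stable manifold theorem for degenerate fixed points with applications to celestial mechanics. \emph{J. Differential Equations}, 14:70--88, 1973.

\bibitem[Mos73]{Mos} J.~Moser. \emph{Stable and Random Motions in Dynamical Systems}. Princeton University Press, 1973.

\bibitem[Pas26]{Pas} A.~Pasiut. Oscillatory motion to collision and infinity in the Earth-Moon restricted three body problem. arXiv:2608.05400, 2026.

\bibitem[PT22]{PT} J.~Paradela and S.~Terracini. Oscillatory motions in the restricted 3-body problem: a functional analytic approach. arXiv:2212.05684, 2022.

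\bibitem[Sit60]{Sit} K.~Sitnikov. The existence of oscillatory motions in the three-body problems. \emph{Soviet Physics Dokl.}, 5:647--650, 1960.

\bibitem[Sze67]{Sze} V.~Szebehely. \emph{Theory of Orbits}. Academic Press, 1967.

\bibitem[Xia92]{Xia} Z.~Xia. Melnikov method and transversal homoclinic points in the restricted three-body problem. \emph{J. Differential Equations}, 96:170--184, 1992.

\end{thebibliography}

\end{document}
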